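\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\restr}{\upharpoonright}
\newcommand{\sub}{\subseteq}
\newcommand{\J}{\mathcal J}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathcal R}
\newcommand{\bS}{\mathbb S}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Hom}{\mathsf{H}}
\newcommand{\BFA}{\mathsf{BFA}}
\newcommand{\BPFA}{\mathsf{BPFA}}
\newcommand{\PFA}{\mathsf{PFA}}
\newcommand{\PID}{\mathsf{PID}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\MM}{\mathsf{MM}}
\newcommand{\CH}{\mathsf{CH}}
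\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\scc}{\sigma\mbox{-closed}\ast\mbox{c.c.c.}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Lim}{Lim}

\title[A bound on the continuum that needs no collapse]{Bounded forcing axioms, coherent sequences, and a bound on the continuum that needs no collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the bounded forcing axiom for $\scc$ posets, and hence the Bounded Axiom A Forcing Axiom, implies $2^{\aleph_0}=\aleph_2$. The proof goes through two $\Pi_2$ statements about $H(\omega_2)$ whose instances can be forced, under $\CH$, by proper posets with the $\aleph_2$-c.c. A version of these statements which still bounds the continuum holds in a proper $\aleph_2$-c.c.\ extension of any model of $\GCH$. The same coding shows that the P-ideal dichotomy, together with a saturated ideal on $\omega_1$, implies $2^{\aleph_1}=\aleph_2$.
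\end{abstract}

\maketitle

\section{Introduction}

Strong forcing axioms at $\aleph_1$ decide the size of the continuum. Todor\v{c}evi\'c and Veli\v{c}kovi\'c proved that $\PFA$ implies $2^{\aleph_0}=\aleph_2$ (see \cite{Vel}). The same conclusion was later drawn from bounded axioms, which speak only about objects of size $\aleph_1$. For a class $\mathcal K$ of posets we use Bagaria's formulation \cite{Bagaria} of the bounded forcing axiom $\BFA(\mathcal K)$: every $\Sigma_1$ statement with parameters in $H(\omega_2)$ which is forced by a member of $\mathcal K$ is true. Todor\v{c}evi\'c \cite{Tod02} derived $2^{\aleph_0}=\aleph_2$ from Bounded Martin's Maximum, and Moore \cite{MooreMRP} derived it from $\BPFA$, the bounded axiom for proper posets. Caicedo and Veli\v{c}kovi\'c \cite{CV} then showed that if $\BPFA$ holds in the universe and in an inner model with the same $\omega_2$, then that model contains every subset of $\omega_1$. In each of these three proofs, a subset of $\omega_1$ or a real is coded by ordinals below $\omega_2$, and the poset producing the code collapses $\omega_2$.

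Axioms for posets with the $\aleph_2$-chain condition have behaved differently. Asper\'o and Mota \cite{AM1, AM2} showed that several of them, among which is $\MA^{1.5}_\kappa$, are consistent with a large continuum. Asper\'o and Tananimit \cite{AT} found a limit to this: $\MM_{\aleph_2}(\aleph_2\mbox{-c.c.})$ is false. Their arguments need $\aleph_2$-many dense sets. Asper\'o and Golshani \cite{AG} have announced a model with large continuum satisfying the $\Sigma_1$ statements which can be forced, over models of $\CH$, by $\aleph_1$-linked symmetrically proper posets. They suggest that a fragment of $\PFA$ should decide the continuum only if it involves enough collapsing.

In this paper we bound the continuum by statements about objects of size $\aleph_1$ which can be forced without collapsing anything. Reals will be coded by functions from $\omega_1$ to $\omega_1$, in place of ordinals. We need two principles.

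By an \emph{ideal} on a set $Z$ we mean an ideal of countable subsets of $Z$ containing the finite sets. A set $X\sub Z$ is \emph{inside} an ideal $\J$ if all its countable subsets are in $\J$, and it is \emph{orthogonal to} $\J$ if it has finite intersection with every member of $\J$. We call $\J$ \emph{thin} if $\J\cap\mathcal P(Y)$ is countably generated for every countable $Y\sub Z$.

\begin{definition}
$\D$ is the statement that for every thin ideal $\J$ on $\omega_1$, either
\begin{enumerate}
\item some uncountable set is orthogonal to $\J$, or
\item $\omega_1$ is a countable union of sets inside $\J$.
\end{enumerate}
\end{definition}

This is a small fragment of the P-ideal dichotomy $\PID$ (\cite{AbTod, Tod00}). Recall that an ideal is a \emph{P-ideal} if any countably many of its members are included, modulo finite sets, in a single member. $\PID$ says that for every P-ideal $\mathcal I$ on a set $Z$, either some uncountable set is inside $\mathcal I$, or $Z$ is a countable union of sets orthogonal to $\mathcal I$.

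\begin{fact}\label{pid-d}
$\PID$ implies $\D$.
\end{fact}

\begin{proof}
Let $\J$ be thin and let $\mathcal I$ consist of the countable sets orthogonal to $\J$. Given $Y_n\in\mathcal I$ for $n<\omega$, let $(W_n)_{n<\omega}$ be increasing and cofinal in $\J\cap\mathcal P(\bigcup_nY_n)$. Then $\bigcup_n(Y_n\setminus W_n)\in\mathcal I$, so $\mathcal I$ is a P-ideal. A similar diagonalization shows that every countable set not in $\J$ has an infinite subset in $\mathcal I$. Hence the sets orthogonal to $\mathcal I$ are inside $\J$, and clearly those inside $\mathcal I$ are orthogonal to $\J$.
\end{proof}

A sequence $\vec u=(u_\beta\,:\,\beta<\omega_1)$ of functions with $\dom(u_\beta)=\beta$ is \emph{coherent} if any two of them differ at only finitely many points of their common domain. A set $X\sub\omega_1$ is \emph{$i$-homogeneous for $\vec u$} if for every $\beta$ we have $u_\beta(\delta)=i$ for all but finitely many $\delta\in X\cap\beta$. It is \emph{homogeneous} if it is $i$-homogeneous for some $i$. A $0$-homogeneous set and a $1$-homogeneous set have finite intersection.

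\begin{definition}
Given a stationary $S\sub\omega_1$, $\Hom(S)$ is the statement that for every coherent sequence $\vec u$ of functions into $2$ there is a club $C\sub\omega_1$ such that $C\cap S$ is a countable union of sets homogeneous for $\vec u$.
\end{definition}

We regard a thin ideal $\J$ on $\omega_1$ as given by a sequence listing a countable cofinal subset of each $\J\cap\mathcal P(\beta)$. Then $\D$ and $\Hom(S)$ are $\Pi_2$ statements about $H(\omega_2)$ in the parameters $\omega_1$ and $S$. Our main results are as follows.

\begin{theorem}\label{main}
Let $S\sub\omega_1$ be stationary.
\begin{enumerate}
\item $\D+\Hom(S)$ implies $2^{\aleph_0}\leq\aleph_2$.
\item $\BFA(\scc)$ implies $\D+\Hom(\omega_1)$, and hence $2^{\aleph_0}=\aleph_2$. Under $\CH$, each instance of $\D$ or $\Hom(\omega_1)$ is forced by an $\aleph_1$-linked proper poset.
\item If $\GCH$ holds and $\omega_1\setminus S$ is stationary, then there is a proper poset with the $\aleph_2$-c.c.\ forcing $\D+\Hom(S)+2^{\aleph_0}=\aleph_2$.
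\end{enumerate}
\end{theorem}

Part (2) strengthens Moore's theorem, and we will extend the theorem of Caicedo and Veli\v{c}kovi\'c on inner models in the same way. In particular the continuum is decided by the Bounded Axiom A Forcing Axiom, which Weinert \cite{Weinert} showed to be strictly weaker than $\BPFA$. As far as we know, this was open. Parts (1) and (2) also show that the absoluteness considered in \cite{AG} cannot be extended to all $\aleph_1$-linked proper posets while keeping the continuum large.

We know of two earlier derivations of $2^{\aleph_0}=\aleph_2$ from Ramsey-type axioms which can be forced while preserving cardinals. Both use the Open Colouring Axiom of Abraham, Rubin and Shelah. It is combined with full Martin's Axiom in \cite{ARS}, and with Todor\v{c}evi\'c's Open Colouring Axiom in \cite{MooreOCA}. In both cases the second axiom is applied to an object of size $\aleph_2$, so these arguments are not available for bounded forcing axioms. From \cite{MooreOCA} we take the plan of using one principle to code every real and another to show that few reals are coded in any bounded region.

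Our results stop short of answering the following question from \cite{AG}, since we can verify the chain condition of our posets only under $\CH$.

\begin{question}
Is $\PFA$, restricted to posets with the $\aleph_2$-c.c., compatible with $2^{\aleph_0}>\aleph_2$?
\end{question}

Section \ref{s-code} introduces the coding. The three parts of Theorem \ref{main} are proved in Sections \ref{s-bound}, \ref{s-bfa} and \ref{s-iter}. In Section \ref{s-pid} we apply the coding to $\PID$, showing for example that $\PID$ and a saturated ideal on $\omega_1$ together imply $2^{\aleph_1}=\aleph_2$.

Reals are members of $2^\omega$, $\Lim(\omega_1)$ is the set of nonzero countable limit ordinals, and $\delta_N=N\cap\omega_1$ for a countable model $N$.

\section{$\D$ implies that every real has a code}\label{s-code}

We use two objects obtained from walks on countable ordinals. The first is a coherent sequence $(e_\beta\,:\,\beta<\omega_1)$ of finite-to-one functions $e_\beta:\beta\to\omega$ (\cite{Tod87}). The second is the colouring in the following theorem.

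\begin{theorem}[Moore, \cite{MooreL}]\label{moore}
There is $c:[\omega_1]^2\to 2^{<\omega}$ such that for all uncountable $X$, $Y\sub\omega_1$ and every $s\in 2^{<\omega}$ there are $\xi\in X$ and $\eta\in Y$ with $\xi<\eta$ and $c(\xi,\eta)=s$.
\end{theorem}

We take $c$ to be Moore's function $\mathrm{osc}^*$, followed by an enumeration of $2^{<\omega}$. It is defined in an absolute way from an arbitrary ladder system. Hence it keeps its property in every outer model with the same $\omega_1$.

Let $\Gamma=\{(\gamma,\xi)\,:\,\gamma<\xi<\omega_1\}$ and $\Gamma_\beta=\{(\gamma,\xi)\in\Gamma\,:\,\xi<\beta\}$. The \emph{$\gamma$-th column} of a set $A\sub\Gamma$ consists of its members with first coordinate $\gamma$. For $(\gamma,\xi)\in\Gamma_\beta$ let
$$b_\beta(\gamma,\xi)=\min\bigl(\{\eta\,:\,\xi<\eta<\beta,\ e_\beta(\eta)\leq e_\beta(\gamma)\}\cup\{\beta\}\bigr)$$
and
$$h_\beta(\gamma,\xi)=c(\xi,b_\beta(\gamma,\xi)).$$

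\begin{definition}\label{def-code}
Let $\vec r=(r_\gamma\,:\,\gamma<\omega_1)$ be a sequence of reals. A set $A\sub\Gamma$ \emph{follows} $\vec r$ in case
\begin{enumerate}
\item all columns of $A$ are finite, and
\item for all $\beta<\omega_1$ and $n<\omega$, we have $r_\gamma\restr n\sub h_\beta(\gamma,\xi)$ for all but finitely many $(\gamma,\xi)\in A\cap\Gamma_\beta$.
\end{enumerate}
A \emph{code for $\vec r$} is an uncountable set following $\vec r$. A \emph{code for a real $r$} is a code for the constant sequence with value $r$.
\end{definition}

\begin{theorem}\label{codes}
$\D$ implies that every $\omega_1$-sequence of reals has a code.
\end{theorem}

The proof rests on two lemmas, which pull in opposite directions. The functions $h_\beta$ cohere outside finitely many columns, and yet they take arbitrary values within uncountable columns.

\begin{lemma}\label{coh}
If $\beta<\beta'<\omega_1$, then $h_\beta$ and $h_{\beta'}$ agree on all but finitely many columns of $\Gamma_\beta$.
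\end{lemma}

\begin{proof}
Choose $m>e_{\beta'}(\beta)$ which also exceeds $e_\beta(\eta)$ and $e_{\beta'}(\eta)$ for each of the finitely many $\eta<\beta$ at which these values differ. All but finitely many $\gamma<\beta$ satisfy $e_\beta(\gamma)\geq m$. For such a $\gamma$, the numbers $e_\beta(\gamma)$ and $e_{\beta'}(\gamma)$ have a common value $l$. For $\eta<\beta$ we have $e_\beta(\eta)\leq l$ if and only if $e_{\beta'}(\eta)\leq l$, and moreover $e_{\beta'}(\beta)\leq l$. Therefore $b_\beta(\gamma,\xi)=b_{\beta'}(\gamma,\xi)$ whenever $\gamma<\xi<\beta$.
\end{proof}

\begin{lemma}\label{fat}
If $Z\sub\Gamma$ has infinitely many uncountable columns, then for every $\vec r$ there is an infinite subset of $Z$ following $\vec r$.
\end{lemma}

\begin{proof}
Let $\gamma_k$, for $k<\omega$, be distinct and such that each $X_k=\{\xi\,:\,(\gamma_k,\xi)\in Z\}$ is uncountable. Let $s_k=r_{\gamma_k}\restr k$. By Theorem \ref{moore}, for each $k$ and each $\zeta<\omega_1$, all but countably many $\delta$ satisfy $c(\xi,\delta)=s_k$ for some $\xi\in X_k$ with $\zeta<\xi<\delta$. Closing off, we find a limit ordinal $\delta$, above all the $\gamma_k$, such that for every $k$ the set of $\xi\in X_k\cap\delta$ with $c(\xi,\delta)=s_k$ is cofinal in $\delta$.

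Choose $\xi_k$ in this set above the finite set $\{\eta<\delta\,:\,e_\delta(\eta)\leq e_\delta(\gamma_k)\}$. Then $b_\delta(\gamma_k,\xi_k)=\delta$, so $h_\delta(\gamma_k,\xi_k)=s_k$. The set $\{(\gamma_k,\xi_k)\,:\,k<\omega\}$ has at most one point in each column and satisfies clause (2) of Definition \ref{def-code} for $\beta=\delta$. By Lemma \ref{coh}, it satisfies that clause for all $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{codes}]
Given $\vec r$, let $\J$ be the ideal on $\Gamma$ generated by the countable subsets of columns and the sets
$$W_{\beta,n}=\{(\gamma,\xi)\in\Gamma_\beta\,:\,r_\gamma\restr n\not\sub h_\beta(\gamma,\xi)\}.$$
A set follows $\vec r$ exactly when it is orthogonal to $\J$. By Lemma \ref{coh}, $\J\cap\mathcal P(\Gamma_\beta)$ is generated by the columns of $\Gamma_\beta$ and the sets $W_{\beta,n}$, for $n<\omega$. So $\J$ is thin.

If $\Gamma$ is covered by countably many sets, then one of them has uncountably many uncountable columns, and by Lemma \ref{fat} that set is not inside $\J$. Since $|\Gamma|=\aleph_1$, $\D$ yields an uncountable set orthogonal to $\J$.
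\end{proof}

\section{$\D+\Hom(S)$ implies $2^{\aleph_0}\leq\aleph_2$}\label{s-bound}

We now prove part (1) of Theorem \ref{main}, along with a version for inner models.

\begin{theorem}\label{bound}
Suppose $S\sub\omega_1$ is stationary and $\D+\Hom(S)$ holds.
\begin{enumerate}
\item $2^{\aleph_0}\leq\aleph_2$.
\item If $M$ is an inner model of $\ZFC$ such that $\omega_2^M=\omega_2$, $S\in M$, and $M\models\D+\Hom(S)+\lnot\CH$, then every real is in $M$.
\end{enumerate}
\end{theorem}

Given a code $A$, let
$$f_A(\delta)=\min\{\xi\,:\,(\gamma,\xi)\in A\mbox{ for some }\gamma\geq\delta\}.$$
This is defined for all $\delta<\omega_1$, since $A$ is uncountable with finite columns, and $f_A(\delta)>\delta$. We will see that few reals have a code $A$ for which $f_A$ is often below a given function.

Let $F:\omega_1\to\omega_1$ satisfy $F(\delta)>\delta$ for all $\delta$, and let $C_F$ be the club of ordinals in $\Lim(\omega_1)$ closed under $F$. For each $\delta$ fix an enumeration, possibly with repetitions,
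$$\{g_m(\delta)\,:\,m<\omega\}=\{(\gamma,\xi)\,:\,\delta\leq\gamma<\xi\leq F(\delta)\}.$$
For $m$, $n<\omega$ define $u^{m,n}_\beta:\beta\to2$ by letting $u^{m,n}_\beta(\delta)=1$ if and only if $\delta\in C_F$, $g_m(\delta)\in\Gamma_\beta$, and the sequence $h_\beta(g_m(\delta))$ is defined and equal to $1$ at $n$.

\begin{lemma}\label{transversal}
Each $\vec u^{\,m,n}=(u^{m,n}_\beta\,:\,\beta<\omega_1)$ is coherent. If $A$ is a code for a real $r$, then $\{\delta\in C_F\,:\,g_m(\delta)\in A\}$ is $r(n)$-homogeneous for $\vec u^{\,m,n}$.
\end{lemma}

\begin{proof}
If $\delta<\delta'$ are in $C_F$, then $g_m(\delta)\in\Gamma_{\delta'}$. Hence the points $g_m(\delta)$, for $\delta\in C_F$, lie in distinct columns, and for each $\beta$ there is at most one $\delta\in C_F\cap\beta$ with $g_m(\delta)\notin\Gamma_\beta$. The first assertion now follows from Lemma \ref{coh}, and the second from Definition \ref{def-code}.
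\end{proof}

Let us say that $X\sub C_F$ is \emph{$F$-settled} if for all $m$ and $n$ it is a countable union of sets homogeneous for $\vec u^{\,m,n}$.

\begin{lemma}\label{few}
If $X$ is $F$-settled, then there is a set $R$ of at most $\aleph_1$ reals for which the following holds, in $V$ and in every outer model with the same $\omega_1$. If $A$ is a code for a real $r$ and $f_A(\delta)\leq F(\delta)$ for uncountably many $\delta\in X$, then $r\in R$.
\end{lemma}

\begin{proof}
Choose functions $t_m:X\to2^\omega$ such that each set $\{\delta\in X\,:\,t_m(\delta)(n)=i\}$ is a countable union of $i$-homogeneous sets for $\vec u^{\,m,n}$. Let $R$ be the union of their ranges.

Let $A$ and $r$ be as stated. For some $m$, the set $T=\{\delta\in X\,:\,g_m(\delta)\in A\}$ is uncountable. For each $n$, $T$ is $r(n)$-homogeneous for $\vec u^{\,m,n}$ by Lemma \ref{transversal}, so only countably many $\delta\in T$ have $t_m(\delta)(n)\neq r(n)$. Hence $t_m(\delta)=r$ for some $\delta\in T$.
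\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
For each real $r$, choose a code $A_r$ by Theorem \ref{codes} and let $f_r=f_{A_r}$. Countably many applications of $\Hom(S)$ give a club $C_r$ such that $C_r\cap S$ is $f_r$-settled. Let $R_r$ be the set provided by Lemma \ref{few}. Given reals $r$ and $r'$, one of the inequalities $f_{r}(\delta)\leq f_{r'}(\delta)$ and $f_{r'}(\delta)\leq f_{r}(\delta)$ holds for uncountably many $\delta\in C_r\cap C_{r'}\cap S$. Therefore
\begin{equation}\label{pair}
r\in R_{r'}\quad\mbox{or}\quad r'\in R_r.
\end{equation}
Suppose $B$ is a set of $\aleph_2$ reals. For any real $r'$ there is some $r\in B\setminus R_{r'}$, and then $r'\in R_r$. Thus $2^\omega=\bigcup_{r\in B}R_r$, which proves (1).

For (2), note that $\omega_1^M=\omega_1$. Take $(e_\beta\,:\,\beta<\omega_1)$ and $c$ from $M$, and let $B\in M$ be a set of $\aleph_2$ reals. For $r\in B$ choose $A_r$, $C_r$ and $R_r$ in $M$, and for all other reals choose them in $V$. Being a code is absolute and Lemma \ref{few} applies to outer models, so (\ref{pair}) still holds. Hence $2^\omega=\bigcup_{r\in B}R_r\sub M$.
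\end{proof}

\section{$\BFA(\scc)$ implies $2^{\aleph_0}=\aleph_2$}\label{s-bfa}

Here we show how to force single instances of our two principles.

\begin{theorem}\label{instance}
The conclusion of any given instance of $\D$ or $\Hom(\omega_1)$ is forced by a $\scc$ poset. If $\CH$ holds, this poset can be taken to be $\aleph_1$-linked.
\end{theorem}

The scheme of adding a fast club by $\sigma$-closed forcing and then homogeneous sets by c.c.c.\ forcing is the one used by Todor\v{c}evi\'c in \cite{Tod83}. Our $\sigma$-closed poset will also choose the points to be homogenized. For the sake of Section \ref{s-iter}, we let the instance be given by a name in an auxiliary c.c.c.\ poset.

Call a poset \emph{good} if for every name $\dot B$ for a meagre subset of $\omega^\omega$ there is a meagre set $B$ such that every $z\in\omega^\omega\setminus B$ is forced to be outside $\dot B$. After forcing with a good poset, the ground model's $\omega^\omega$ is nonmeagre. We include the proof of the following standard fact (see \cite[Chapter 6]{BJ}).

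\begin{fact}\label{good}
Countable posets are good, and so are finite support iterations of good c.c.c.\ posets.
\end{fact}

\begin{proof}
It suffices to consider names for sets $[\dot T]$, with $\dot T$ a nowhere dense tree. For each condition $p$, the set $\{z\,:\,p\Vdash z\in[\dot T]\}$ is nowhere dense, which proves the first assertion. For the second, argue by induction on the length. Only limits of cofinality $\omega$ need attention, so let the iteration be $\bigcup_n\bP_n$. In $V^{\bP_n}$, interpret $\dot T$ as a nowhere dense tree $T_n$ along a decreasing sequence in the quotient. Let $B$ work for all the resulting $\bP_n$-names $[\dot T_n]$. If $p\in\bP_n$ forces $z\in[\dot T]$, then it forces $z\in[\dot T_n]$, and so $z\in B$.
\end{proof}

Fix a stationary $S\sub\omega_1$, a good c.c.c.\ poset $\bP$, a $\bP$-name $\dot\J$ for a thin ideal on $\omega_1$, and sets $K_\delta$ for $\delta\in\Lim(\omega_1)$, of one of the following two kinds.

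\begin{itemize}
\item[(I)] It is forced that $\omega_1$ is not a countable union of sets inside $\dot\J$, and $K_\delta=\omega_1\setminus\delta$.
\item[(II)] $K_\delta=\{\delta,\delta+1\}$ and, for some name for a coherent sequence $\vec u$ of functions into $2$, $\dot\J$ names the ideal generated by the finite sets and the sets
$$W_\beta=\{\delta+i\,:\,\delta\in\Lim(\omega_1)\cap\beta,\ i<2,\ u_\beta(\delta)\neq i\}.$$
\end{itemize}

In case (II), coherence implies that for limit $\beta$ the ideal $\J\cap\mathcal P(\beta)$ is generated by $W_\beta$ and the finite sets. So $\J$ is indeed thin, and a set inside $\J$ includes $K_\delta$ for only finitely many $\delta$.

A \emph{rule} is a sequence $(\dot O_\gamma\,:\,\gamma<\omega_1)$ of nice $\bP$-names for sets inside $\dot\J$. Let $\Phi$ be a countable set of rules and let $\delta\in\Lim(\omega_1)$. We write $\dot O(\Phi,\delta)$ for a name for the union of all the $\dot O_\gamma$, for $\gamma<\delta$, coming from rules in $\Phi$. We say that $\delta$ is \emph{$\Phi$-open} if $\bP$ forces $K_\delta\not\sub\dot O(\Phi,\delta)$.

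\begin{lemma}\label{open}
For every countable set $\Phi$ of rules there is a club of $\Phi$-open ordinals. If $\Phi_0\sub\Phi_1\sub\cdots$ and $\delta$ is $\Phi_n$-open for all $n$, then $\delta$ is $\bigcup_n\Phi_n$-open.
\end{lemma}

\begin{proof}
In case (I) every $\delta\in\Lim(\omega_1)$ is $\Phi$-open for every countable $\Phi$. In case (II), the union of any two sets named in $\Phi$ is inside $\J$, so it includes only finitely many $K_\delta$. Hence in $V^{\bP}$ there is a club of $\delta$ with $K_\delta\not\sub O(\Phi,\delta)$, and by the c.c.c.\ some club in $V$ is forced to be contained in it. The second assertion holds in case (II) because $K_\delta$ is finite.
\end{proof}

We define a poset $\bS=\bS(\bP,\dot\J,S)$. Its conditions are tuples $q=(a_q,s_q,\Phi_q,E_q)$ such that:

\begin{enumerate}
\item $a_q$ is a closed bounded subset of $\Lim(\omega_1)$;
\item $s_q$ is a function on $a_q\cap S$, and each $s_q(\delta)$ is a nice $\bP$-name for a member of $K_\delta$ which is forced to be below every $\delta'\in a_q$ with $\delta'>\delta$;
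\item $\Phi_q$ is a countable set of rules;
\item $E_q$ is a club of $\Phi_q$-open ordinals.
\end{enumerate}

We call $(a_q,s_q)$ the \emph{stem} of $q$. We let $q'\leq q$ if and only if:

\begin{enumerate}
\item $a_{q'}$ end-extends $a_q$, $s_q\sub s_{q'}$, $\Phi_q\sub\Phi_{q'}$ and $E_{q'}\sub E_q$;
\item $a_{q'}\setminus a_q\sub E_q$;
\item $\bP$ forces $s_{q'}(\delta)\notin\dot O(\Phi_q,\delta)$ for every $\delta\in(a_{q'}\setminus a_q)\cap S$.
\end{enumerate}

\begin{lemma}\label{closed}
$\bS$ is $\sigma$-closed, and conditions with the same stem are compatible. Any condition can be extended so as to contain a given rule, to have its club contained in a given club, and to have its stem reach beyond a given countable ordinal.
\end{lemma}

\begin{proof}
Rules can be added and clubs shrunk by Lemma \ref{open}, and this also gives the assertion about compatibility. To lengthen the stem of $q$, choose a large $\delta\in E_q$ above all possible values of the names in the stem. If $\delta\in S$, attach to it a name for a member of $K_\delta\setminus\dot O(\Phi_q,\delta)$.

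Let $(q_n)_{n<\omega}$ be decreasing, $\Phi=\bigcup_n\Phi_{q_n}$ and $E=\bigcap_nE_{q_n}$. By Lemma \ref{open}, all members of $E$ are $\Phi$-open. If the stems are eventually constant, their final value together with $\Phi$ and $E$ is a lower bound. Otherwise $\delta=\sup\bigcup_na_{q_n}$ belongs to $E$. We then add $\delta$ to the union of the stems, attaching a name for a member of $K_\delta\setminus\dot O(\Phi,\delta)$ if $\delta\in S$.
\end{proof}

Since $\sigma$-closed forcing preserves the c.c.c.\ of $\bP$, the extension by $\bS\times\bP$ preserves $\omega_1$ and has no countable sequences of ordinals beyond those in $V^{\bP}$. In this extension the generic stems yield a club $C$ and a strictly increasing sequence $(x_\delta\,:\,\delta\in C\cap S)$ with $x_\delta\in K_\delta$. For a finite $d\sub C\cap S$, let $x_d$ be the increasing enumeration of $\{x_\delta\,:\,\delta\in d\}$.

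A tuple \emph{avoids} a set $W$ if none of its entries is in $W$. Let us call $Y\sub\omega_1^k$ \emph{wide} if there is a countable $Y'\sub Y$ such that every $W\in\J$ is avoided by some member of $Y'$. For $k=0$ this just means that $Y$ is nonempty. Writing $Y_t=\{t'\,:\,t^\frown t'\in Y\}$, we have for $k>0$:
\begin{equation}\label{fubini}
\mbox{if $Y$ is not wide, then }\{y\,:\,Y_{(y)}\mbox{ is wide}\}\mbox{ is inside }\J.
\end{equation}
Indeed, otherwise this set has a countable subset $Z\notin\J$. Every $W\in\J$ omits some $y\in Z$, so the witnesses for the sets $Y_{(y)}$, $y\in Z$, combine into a witness for $Y$.

The key property of the generic sequence is this.

\begin{lemma}\label{wide}
In $V^{\bS\times\bP}$, if $0<k<\omega$ and $\mathcal D$ is an uncountable family of pairwise disjoint $k$-element subsets of $C\cap S$, then $\{x_d\,:\,d\in\mathcal D\}$ is wide.
\end{lemma}

\begin{proof}
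Let $G$ be $\bP$-generic and work in $V[G]$. Suppose $q_0\in\bS$ forces that $\dot{\mathcal D}$ is such a family. For $q\leq q_0$ let $Y^q$ be the set of tuples $(s_{q'}(\delta)^G\,:\,\delta\in d)$, where $q'\leq q$, $d\sub a_{q'}\cap S$ and $q'\Vdash d\in\dot{\mathcal D}$.

\begin{claim}\label{cl-wide}
$Y^q$ is wide for every $q\leq q_0$.
\end{claim}

\begin{proof}
Suppose $Y=Y^q$ is not wide. For each $t\in\omega_1^{<k}$ such that $Y_t$ is not wide, the set $O^t=\{y\,:\,Y_{t^\frown(y)}\mbox{ is wide}\}$ is inside $\J$ by (\ref{fubini}). For all other $t\in\omega_1^{<k}$ let $O^t=\emptyset$. Fix in $V$ an enumeration $(t_\gamma\,:\,\gamma<\omega_1)$ of $\omega_1^{<k}$ and a club $E$ of ordinals $\delta$ with $\delta^{<k}\sub\{t_\gamma\,:\,\gamma<\delta\}$. There is a rule in $V$ whose interpretation by $G$ is $(O^{t_\gamma}\,:\,\gamma<\omega_1)$. Let $q_1\leq q$ contain this rule and satisfy $E_{q_1}\sub E$.

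Since $\dot{\mathcal D}$ is forced to be uncountable and pairwise disjoint, there are $q'\leq q_1$ and $d=\{\delta_0<\dots<\delta_{k-1}\}\sub a_{q'}\setminus a_{q_1}$ such that $q'\Vdash d\in\dot{\mathcal D}$. Let $t=(s_{q'}(\delta_i)^G\,:\,i<k)$, so that $t\in Y$. For each $i<k$, the entries of $t\restr i$ are below $\delta_i\in E$, and therefore $t(i)\notin O^{t\restr i}$. By induction on $i\leq k$, it follows that $Y_{t\restr i}$ is not wide. For $i=k$ this says that $t\notin Y$, a contradiction.
\end{proof}

In $V$, take a countable $N\preccurlyeq H(\chi)$, for $\chi$ large, containing $\bP$, $\bS$, $\dot\J$, $q_0$ and a $\bP$-name for $\dot{\mathcal D}$. Then $N[G]\cap V=N$. Let $\{W^m\,:\,m<\omega\}$ be cofinal in $\J\cap\mathcal P(\delta_N)$. Let $\Delta_m$ be the set of $q'\in\bS\cap N$ for which there is $d\sub a_{q'}\cap S$ such that $q'\Vdash d\in\dot{\mathcal D}$ and $(s_{q'}(\delta)^G\,:\,\delta\in d)$ avoids $W^m$.

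If $q\leq q_0$ is in $N$, then by Claim \ref{cl-wide} there is a countable witness to the wideness of $Y^q$ in $N[G]$. Its members are in $N[G]$, and each of them comes from an extension of $q$ in $N$. So every $\Delta_m$ is dense below $q_0$ in $\bS\cap N$.

The decreasing sequences in $\bS\cap N$ starting with $q_0$ are the branches of a tree in $V$ isomorphic to $\omega^{<\omega}$. Those meeting every $\Delta_m$ form a comeagre set in $V[G]$. As $\bP$ is good, one of them is in $V$, and so it has a lower bound $q^*\in\bS$. This condition forces that every $W\in\J$ is avoided by $x_d$ for some $d\in\dot{\mathcal D}$ with $d\sub\delta_N$. Since $q_0$ was arbitrary, the lemma follows.
\end{proof}

In $V^{\bS\times\bP}$, let $\bR$ consist of the triples $(v,n,W)$ where $n<\omega$, $v$ is a finite partial function from $C\cap S$ to $n$, and $W\in\J$. We let $(v',n',W')\leq(v,n,W)$ if and only if:
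\begin{enumerate}
\item $v\sub v'$, $n\leq n'$ and $W\sub W'$;
\item $x_\delta\notin W$ for every $\delta\in\dom(v')\setminus\dom(v)$ with $v'(\delta)<n$.
\end{enumerate}
Two conditions $(v,n,W)$ and $(v',n',W')$ are compatible exactly when $(v\cup v',\max\{n,n'\},W\cup W')$ is a common extension.

\begin{lemma}\label{ccc}
$\bR$ is c.c.c.\ and good.
\end{lemma}

\begin{proof}
Let $(v_\alpha,n_\alpha,W^\alpha)$, for $\alpha<\omega_1$, be conditions. We may assume that $n_\alpha$ is constant, that the domains form a $\Delta$-system on whose root the $v_\alpha$ agree, and that the parts $d_\alpha$ outside the root have a fixed size $k$. If $k=0$, any two of the conditions are compatible. Otherwise, Lemma \ref{wide} gives a countable $I\sub\omega_1$ such that every member of $\J$ is avoided by $x_{d_\alpha}$ for some $\alpha\in I$. Choose $\alpha'\notin I$ such that $x_{d_{\alpha'}}$ avoids the countable set $\bigcup_{\alpha\in I}W^\alpha$, and then $\alpha\in I$ such that $x_{d_\alpha}$ avoids $W^{\alpha'}$. The conditions indexed by $\alpha$ and $\alpha'$ are compatible.

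For goodness it now suffices, by Fact \ref{good}, to show that every countable subset of $\bR$ lies in a countable complete suborder. Let $\beta<\omega_1$, and let $\mathcal B$ be a countable cofinal subset of $\J\cap\mathcal P(\beta)$ closed under finite unions. Let $\bR'$ consist of the conditions $(v,n,W)$ with $W\in\mathcal B$ and $x_\delta<\beta$ for all $\delta\in\dom(v)$. Every countable subset of $\bR$ lies in such an $\bR'$, and members of $\bR'$ compatible in $\bR$ are compatible in $\bR'$. Given $(v,n,W)\in\bR$, choose $W'\in\mathcal B$ including $W\cap\beta$. Then every extension of $(v\restr\{\delta\,:\,x_\delta<\beta\},n,W')$ in $\bR'$ is compatible with $(v,n,W)$.
\end{proof}

\begin{lemma}\label{solves}
In case (I), $\bR$ adds an uncountable set orthogonal to $\J$. In case (II), it forces that $C\cap S$ is a countable union of sets homogeneous for $\vec u$.
\end{lemma}

\begin{proof}
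Given a condition $(v,n,W)$, we can increase $n$, enlarge $W$, and add any new $\delta\in C\cap S$ to the domain with value $n$. So the generic function $v^*$ is defined on all of $C\cap S$, and each $Z_m=\{x_\delta\,:\,v^*(\delta)=m\}$ is orthogonal to $\J$. One of these sets is uncountable. In case (II), $\{\delta\in C\cap S\,:\,\delta+i\in Z_m\}$ is $i$-homogeneous, because $Z_m\cap W_\beta$ is finite for every $\beta$. These sets cover $C\cap S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{instance}]
If the second alternative of $\D$ holds for the given ideal, the trivial poset works. For any other instance, take $\bP$ trivial and $S=\omega_1$, and force with $\bS\ast\dot\bR$. The pairs $(q,(v,n,W))$ with $(v,n,W)\in V$ and $\dom(v)\sub a_q$ are dense in this poset. Two of them with the same stem and the same second coordinate are compatible, and under $\CH$ there are only $\aleph_1$ possibilities for these data.
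\end{proof}

\begin{corollary}\label{cor-bfa}
$\BFA(\scc)$ implies $\D+\Hom(\omega_1)$ and $2^{\aleph_0}=2^{\aleph_1}=\aleph_2$. If this axiom holds in $V$ and in an inner model $M$ of $\ZFC$ with $\omega_2^M=\omega_2$, then $\mathcal P(\omega_1)\sub M$.
\end{corollary}

\begin{proof}
The conclusion of each instance of $\D$ or $\Hom(\omega_1)$ is $\Sigma_1$ with parameters in $H(\omega_2)$, so both principles follow by Theorem \ref{instance}. The axiom also implies $\MA_{\aleph_1}$. Hence $\CH$ fails, and every subset of $\omega_1$ is coded by a real relative to any given $\omega_1$-sequence of almost disjoint subsets of $\omega$, which we may take from $M$. Now apply Theorem \ref{bound}.
\end{proof}

The codings in \cite{MooreMRP} and \cite{CV} give definable well-orders, and ours does not seem to.

\begin{question}
Does $\BFA(\scc)$ imply that there is a well-order of the reals definable over $H(\omega_2)$ from parameters?
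\end{question}

\section{$\D+\Hom(S)$ can be forced with the $\aleph_2$-c.c.}\label{s-iter}

We turn to part (3) of Theorem \ref{main}.

\begin{theorem}\label{iter}
($\GCH$) Let $S\sub\omega_1$ be stationary and co-stationary. There is a $\scc$ poset with the $\aleph_2$-c.c.\ which forces $\D+\Hom(S)+2^{\aleph_0}=\aleph_2$.
\end{theorem}

Such a poset is proper, so it preserves the stationarity of $S$ as well as all cardinals.

We build a countable support iteration $(\bQ_\alpha\,:\,\alpha\leq\omega_2)$ of $\sigma$-closed posets and, in $V^{\bQ_\alpha}$, a finite support iteration $\bP_\alpha$ of length $\alpha$ of good c.c.c.\ posets on $\omega_1$. We take the conditions of $\bP_\alpha$ to be finite partial functions from $\alpha$ to $\omega_1$. For $\alpha<\omega_2$ we then have $|\bP_\alpha|\leq\aleph_1$, and $\CH$ holds both before and after forcing with $\bP_\alpha$.

At stage $\alpha<\omega_2$, a bookkeeping function gives us a $\bP_\alpha$-name $\dot\J_\alpha\in V^{\bQ_\alpha}$ of kind (I) or (II). The poset $\bP_\alpha$ is good by Fact \ref{good}, so Section \ref{s-bfa} applies. We let
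$$\bQ_{\alpha+1}=\bQ_\alpha\ast\bS(\bP_\alpha,\dot\J_\alpha,S).$$
In $V^{\bQ_{\alpha+1}}$ we let $\bP_{\alpha+1}=\bP_\alpha\ast\dot\bR_\alpha$, where $\dot\bR_\alpha$ names a copy on $\omega_1$ of the corresponding poset $\bR$. Later $\sigma$-closed forcing preserves the c.c.c.\ of $\bP_{\alpha+1}$ and adds no countable sequences over the extensions by $\bP_\alpha$ and $\bP_{\alpha+1}$. So $\dot\bR_\alpha$ remains a name for a good c.c.c.\ poset, and the construction can continue.

The next lemma is where we use that $S$ is co-stationary. This device is familiar from the forcing of ladder system uniformization on a co-stationary set (see \cite{PIF}).

\begin{lemma}\label{cc}
For every $\alpha\leq\omega_2$, $\bQ_\alpha$ has the $\aleph_2$-c.c.
\end{lemma}

\begin{proof}
For each $\beta<\omega_2$ fix a $\bQ_\beta$-name for a one-to-one enumeration, in type $\omega_1$, of the nice $\bP_\beta$-names for countable ordinals. This identifies every stem at coordinate $\beta$ with a member of $H(\omega_1)^V$. Call $q\in\bQ_\alpha$ \emph{determined} if $q\restr\beta$ decides the stem of $q(\beta)$ for each $\beta$ in its support.

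The determined conditions are dense. To see this, given $q$, choose a countable $N\preccurlyeq H(\chi)$ containing $q$, the iteration and the enumerations, with $\delta_N\notin S$. Let $(q_n)_{n<\omega}$ be a decreasing sequence in $N$ below $q$ meeting all dense open subsets of $\bQ_\alpha$ in $N$. For each $\beta\in N\cap\alpha$, the stem of each $q_n(\beta)$ is decided by some $q_m\restr\beta$, and the decided stems have a union $(a_\beta,s_\beta)\in V$ with $\sup a_\beta=\delta_N$. Form a lower bound with support $N\cap\alpha$, coordinate by coordinate, as in Lemma \ref{closed}. Since $\delta_N\notin S$, no name has to be attached to $\delta_N$. So the stem at $\beta$ is $(a_\beta\cup\{\delta_N\},s_\beta)$, and the lower bound is determined.

By $\CH$ and the $\Delta$-system lemma, among any $\aleph_2$ determined conditions there are two with the same stems on the intersection of their supports. These are compatible by Lemma \ref{closed}.
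\end{proof}

\begin{proof}[Proof of Theorem \ref{iter}]
The poset $\bQ_{\omega_2}\ast\dot\bP_{\omega_2}$ has the required form and, by Lemma \ref{cc}, the $\aleph_2$-c.c. Each poset $\bS(\bP_\alpha,\dot\J_\alpha,S)$ has size at most $2^{\aleph_1}$. Counting names, we see by induction that each $\bQ_\alpha$ has a dense subset of size at most $\aleph_2$ and forces $2^{\aleph_1}=\aleph_2$. By the chain conditions, every subset of $\omega_1$ in the final model appears in the extension by some $\bQ_\alpha\ast\dot\bP_\alpha$ with $\alpha<\omega_2$.

The usual bookkeeping therefore lets us treat every thin ideal on $\omega_1$ and every coherent sequence of functions into $2$ in the final model. When given a name for a thin ideal, we make it of kind (I) by letting it name the ideal of finite sets wherever the second alternative of $\D$ already holds. Lemma \ref{solves} supplies the remaining witnesses, and all witnesses persist to the final model. So $\D+\Hom(S)$ holds there. Cohen reals are added at cofinally many stages, so $2^{\aleph_0}\geq\aleph_2$, and equality follows from Theorem \ref{bound}.
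\end{proof}

Theorem \ref{bound}(2) shows that this iteration cannot be prolonged by any method that adds reals while preserving $\omega_2$ and the stationarity of $S$.

\begin{corollary}
Let $M$ be a model obtained from Theorem \ref{iter}. If $M'\supseteq M$ is an outer model with a new real, in which $S$ is stationary and $\D+\Hom(S)$ holds, then $\omega_2^M<\omega_2^{M'}$.
\end{corollary}

\begin{question}
Can $\D+\Hom(\omega_1)$ be forced over a model of $\GCH$ without collapsing cardinals?
\end{question}

\section{$\PID$ and a saturated ideal imply $2^{\aleph_1}=\aleph_2$}\label{s-pid}

We finish with some consequences of the coding which do not use $\Hom(S)$. By a \emph{saturated ideal} we mean a proper, countably complete, $\aleph_2$-saturated ideal in $\mathcal P(\omega_1)$ containing all countable sets.

\begin{theorem}\label{sat}
If $\D$ holds, and in particular if $\PID$ holds, then there are $2^{\aleph_1}$ uncountable subsets of $\omega_1$ with pairwise countable intersections. If there is also a saturated ideal, then $2^{\aleph_1}=\aleph_2$.
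\end{theorem}

\begin{lemma}\label{ad}
Suppose $A$ and $A'$ are codes for $\vec r$ and $\vec r\,'$, and $r_\gamma\neq r'_\gamma$ for all large enough $\gamma$. Then $A\cap A'$ is countable.
\end{lemma}

\begin{proof}
Otherwise there are $n$ and $\beta$ such that $r_\gamma\restr n\neq r'_\gamma\restr n$ for infinitely many $(\gamma,\xi)\in A\cap A'\cap\Gamma_\beta$. For all but finitely many of them, $h_\beta(\gamma,\xi)$ would extend both sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sat}]
Fix injections $j_\gamma:\mathcal P(\gamma)\to2^\omega$ for $\gamma<\omega_1$. For $B\sub\omega_1$ let $A_B$ be a code for $(j_\gamma(B\cap\gamma)\,:\,\gamma<\omega_1)$, and let $f_B=f_{A_B}$. Lemma \ref{ad} gives the first assertion.

Let $I$ be a saturated ideal. For $B\sub\omega_1$ let
$$\mathcal S_B=\{B'\sub\omega_1\,:\,\{\delta\,:\,f_{B'}(\delta)\leq f_B(\delta)\}\notin I\},$$
and let $(g_m)_{m<\omega}$ be as in Section \ref{s-bound} for $F=f_B$. For every $B'\in\mathcal S_B$ there is $m$ with $\{\delta\,:\,g_m(\delta)\in A_{B'}\}\notin I$. For a fixed $m$ these sets have pairwise countable intersections, so $|\mathcal S_B|\leq\aleph_1$. For all $B$ and $B'$ we have $B\in\mathcal S_{B'}$ or $B'\in\mathcal S_B$. As in the proof of Theorem \ref{bound}, this gives $2^{\aleph_1}\leq\aleph_2$.
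\end{proof}

Hirschorn \cite{Hirschorn} showed that uncountably many random reals add a destructible gap, so that $\PID$ fails after adding them. The following proposition applies to a single random real, and to every Knaster poset adding a real.

\begin{proposition}
Suppose $\bP\times\bP$ is c.c.c. Then $\D$, and hence $\PID$, fails in every extension by $\bP$ that contains a new real.
\end{proposition}

\begin{proof}
Define the functions $h_\beta$ in the ground model. Suppose $p$ forces that $\dot r$ is a new real and that $\dot A$ is a code for it. For uncountably many $x\in\Gamma$ there is $p_x\leq p$ forcing $x\in\dot A$. By the c.c.c.\ of $\bP\times\bP$, some generic filter for this product contains $(p_x,p_x)$ for uncountably many $x$. The two interpretations of $\dot r$ are distinct by mutual genericity, while the two interpretations of $\dot A$ have uncountable intersection. This contradicts Lemma \ref{ad}. So new reals have no codes, and Theorem \ref{codes} applies.
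\end{proof}

Finally, full $\PID$ provides uncountable settled sets, and this ties the continuum to the club filter.

\begin{proposition}
$\PID$ implies that there is a sequence $(E_r\,:\,r\in2^\omega)$ of clubs of $\omega_1$ such that every club is included in $E_r$ for at most $\aleph_1$-many $r$. In particular, every base for the club filter on $\omega_1$ has size at least $2^{\aleph_0}$.
\end{proposition}

\begin{proof}
We first show that for every $F$ as in Section \ref{s-bound} there is an uncountable $F$-settled set. List the sequences $\vec u^{\,m,n}$ as $(\vec u^{\,k})_{k<\omega}$. Let $\mathcal I$ consist of the countable $Y\sub C_F\times2^\omega$ whose projection to $C_F$ is finite-to-one and such that, for all $k$ and $\beta$, we have $u^k_\beta(\delta)=z(k)$ for all but finitely many $(\delta,z)\in Y$ with $\delta<\beta$. By coherence it is enough to check this for one $\beta$ bounding the projection of $Y$. So $\mathcal I$ is a P-ideal, by the argument for Fact \ref{pid-d}.

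Suppose $C_F\times2^\omega=\bigcup_{j<\omega}Z_j$. Take a countable $N\preccurlyeq H(\chi)$ containing $F$ and $(Z_j)_{j<\omega}$, and let $\delta=\delta_N\in C_F$. Let $\mathcal U$ be an ultrafilter on $\delta$ containing $B\cap\delta$ for every $B\in N\cap\mathcal P(\omega_1)$ with $\delta\in B$. Let $z(k)$ be the $\mathcal U$-limit of $u^k_\delta$, and fix $j$ with $(\delta,z)\in Z_j$. For each $l<\omega$, the set of $\gamma$ such that $(\gamma,z')\in Z_j$ for some $z'\supseteq z\restr l$ is in $N$ and contains $\delta$. Hence we can choose $(\gamma_l,z_l)\in Z_j$, with the $\gamma_l<\delta$ distinct, such that $u^k_\delta(\gamma_l)=z(k)=z_l(k)$ for all $k<l$. These pairs form an infinite member of $\mathcal I$, so $Z_j$ is not orthogonal to $\mathcal I$.

By $\PID$ there is an uncountable $Y$ inside $\mathcal I$. For all $k$ and $i$, the set of $\delta$ such that $(\delta,z)\in Y$ for some $z$ with $z(k)=i$ is $i$-homogeneous for $\vec u^{\,k}$. So the projection of $Y$ is uncountable and $F$-settled.

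Now choose a code $A_r$ for each real $r$, and let $E_r$ be the club of limit ordinals closed under $f_{A_r}$. Given a club $E$, let $F(\delta)=\min(E\setminus(\delta+1))$. If $E\sub E_r$, then $f_{A_r}\leq F$ everywhere. By Lemma \ref{few}, this happens for at most $\aleph_1$-many $r$.
\end{proof}

\end{document}
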